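# Unbounded orbits for outer billiards on generic centrally symmetric hexagons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that outer billiards on a Baire-generic centrally symmetric hexagon has uncountably many unbounded orbits. The hexagons with this property have Hausdorff dimension at least 5/3 in their two-dimensional moduli space. For every such hexagon outside a countable union of lines in moduli space, we also prove that each orbit is periodic or unbounded, and that almost every orbit is periodic. The proofs rest on an exact first integral and use no computer calculation.

## 1. Introduction

Let $P$ be a convex polygon. The outer billiard map $T$ reflects a point $z\notin P$ in the vertex where a support line from $z$ touches $P$, the line always being chosen on the same side. An *orbit* is a bi-infinite sequence of iterates, all of which are defined. Following Schwartz, an orbit is *erratic* if, in both time directions, it is unbounded and comes arbitrarily close to the vertex set of $P$.

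Two basic problems are to decide which tables have unbounded orbits (the Moser–Neumann problem) and to determine how much of the plane is periodic. The best previous results are as follows.

* All orbits are bounded for quasi-rational polygons [VS, Ko, GS] and for trapezoids [Ge]. For rational polygons all orbits are periodic.
* Schwartz proved that every irrational kite has erratic orbits [S1, S2]. Up to affine equivalence, kites form a one-parameter family of quadrilaterals. To our knowledge, no other polygon was known to have an unbounded orbit. Non-polygonal examples are due to Dolgopyat–Fayad [DF] and Sorrentino [So].
* Culter proved that every polygon has periodic orbits, and his periodic points have positive lower density [T2]. Almost every orbit is periodic for certain regular polygons; see [T1, R].
* On an irrational kite, the orbits in a certain discrete family of lines are periodic or unbounded, and almost all of them are periodic [S2]. For the Penrose kite, Schwartz extended this to all orbits by a computer-aided proof [S3].

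We treat centrally symmetric convex hexagons, centered at $0$. Let $v_0/2,v_1/2,v_2/2$ be three alternate vertices. They satisfy a relation
$$\lambda_0v_0+\lambda_1v_1+\lambda_2v_2=0,\qquad \lambda_j>0,$$
and convexity means that the $\lambda_j$ satisfy the strict triangle inequalities. The ratio $(\lambda_0:\lambda_1:\lambda_2)$ determines $P$ up to affine equivalence, so the moduli space $\mathcal H$ is two-dimensional. Call $P$ *totally irrational* if the $\lambda_j$ are linearly independent over $\mathbb Q$. This excludes only countably many lines in $\mathcal H$.

**Theorem A.** *The set of hexagons in $\mathcal H$ that have uncountably many erratic orbits contains a dense $G_\delta$. Its intersection with every nonempty open subset of $\mathcal H$ has Hausdorff dimension at least $5/3$.*

**Theorem B.** *Let $P\in\mathcal H$ be totally irrational.*

1. *Every orbit is periodic or unbounded in both directions.*
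2. *For every $r>0$, some orbit comes within $1/r$ of a vertex and also leaves the disc of radius $r$.*
3. *The periodic points form an open set of full measure in $\mathbb R^2\setminus P$.*

Rational hexagons are dense, so Theorem A cannot hold on an open set. We do not decide whether Lebesgue-almost every hexagon has an unbounded orbit. The orbit in Theorem B(2) may depend on $r$.

**Method and credit.** We rewrite the pinwheel map (see [S4]) as a three-term recurrence with rounding, and find that it has an exact first integral. A sign argument then produces walls that orbits can cross only at specified doors. Together these force a singular orbit through a vertex to make long excursions and, generically, to return. Baire's theorem converts it into genuine orbits.

The planar picture in Section 7 is an analogue of Schwartz's arithmetic graph and Embedding Theorem. The language of walls and doors, and the idea of following an orbit at a vertex, also come from [S2]. Lemma 11 uses Culter's simultaneous approximation idea [T2]; compare [Li].

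We write $\{x\}$ for the fractional part and $\|x\|$ for the distance to $\mathbb Z$. A *half-integer* is an element of $\mathbb Z+\frac12$. Implied constants may depend on $P$.

## 2. Chains

We may assume that the $\lambda_j$ are distinct, and we label them so that $\lambda_1<\lambda_0<\lambda_2$. Triples are always extended to 3-periodic sequences. Put
$$\alpha_j=\frac{\lambda_{j+1}-\lambda_{j-1}}{\lambda_j}.$$
Then $\prod(1+\alpha_j)=\prod(1-\alpha_j)$, and so
$$-1<\alpha_0<0<\alpha_1,\alpha_2<1,\qquad \alpha_0+\alpha_1+\alpha_2+\alpha_0\alpha_1\alpha_2=0. \tag{1}$$
The pair $(\alpha_0,\alpha_1)$, with $0<\alpha_1<-\alpha_0<1$, gives smooth coordinates on this dense open part of $\mathcal H$. We normalize $\lambda$ and define a second positive triple $t$ by
$$\lambda=(1-\alpha_1,\ 1+\alpha_0,\ 1+\alpha_0\alpha_1),\qquad t=(1+\alpha_1,\ 1-\alpha_0,\ 1+\alpha_0\alpha_1).$$
We have $t_{j+1}-t_{j-1}=-\alpha_jt_j$. Thus $\lambda_j$ and $(-1)^jt_j$ form a basis of solutions of
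$$x_{j+1}-x_{j-1}=\alpha_jx_j. \tag{2}$$

Define linear forms on the plane by
$$\varphi_j(v_{j-1})=1,\qquad \varphi_j(v_j)=\alpha_j,\qquad \varphi_j(v_{j+1})=-1.$$
Then $P=\bigcap_j\{|\varphi_j|\le\frac12\}$ and $\sum_{j=0}^2t_j\varphi_j=0$. Let $\Sigma_j$ be the strip $\{|\varphi_j|<\frac12\}$.

**Definition.** A *chain* is a real sequence $(u_j)_{j\in\mathbb Z}$ such that
$$u_{j+3}-u_j\in\mathbb Z,\qquad e_j:=u_{j-1}+\alpha_ju_j-u_{j+1}\in[-\tfrac12,\tfrac12].$$
It is *standard* if all $e_j\ne\frac12$, and *regular* if all $|e_j|<\frac12$. It is *positive* if $(-1)^j(u_{j+3}-u_j)\ge0$ for all $j$.

The *points* of a chain are
$$z_j=u_{j-1}v_{j-1}+u_jv_j+u_{j+1}v_{j+1}.$$
They satisfy $\varphi_j(z_j)=e_j$ and $z_{j+1}-z_j\in\mathbb Zv_{j+2}$. Conversely, every sequence with $z_j\in\overline{\Sigma}_j$ and $z_{j+1}-z_j\in\mathbb Zv_{j+2}$ comes from a chain, unique up to adding a multiple of $\lambda$.

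For a regular chain, $z_{j+1}=E_j(z_j)$, where $E_j:\Sigma_j\to\Sigma_{j+1}$ adds the appropriate multiple of $v_{j+2}$. Up to null sets, $E_j$ is an area-preserving bijection.

Put $S=-T$. Since $T$ is odd, $T^n=(-1)^nS^n$, so it suffices to prove our theorems for $S$. We may also replace $T$ by $T^{-1}$.

**Lemma 1.** *After possibly replacing $T$ by $T^{-1}$, the following holds. The points of a regular chain either all equal one interior point of $P$, or occur in order along an $S$-orbit whose remaining points lie on the segments $[z_j,z_{j+1}]$. Every $S$-orbit arises this way. For every regular chain $u$, one of $u,-u$ is positive.*

*Proof.* Put $\xi_j=(-1)^j\varphi_j$ and $V_j=(-1)^jv_{j+2}/2$. The $V_j$ are the consecutive vertices of $P$, and $\xi_j(V_j)=\xi_{j+1}(V_j)=\frac12$. With the appropriate choice of $T^{\pm1}$,
$$S(z)=z-2V_j\quad\text{on}\quad\mathcal C_j=\{\xi_j<\tfrac12<\xi_{j+1}\}.$$
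Each such step lowers both $\xi_j$ and $\xi_{j+1}$ by $1$.

Let $\Sigma_j^+$ be the part of $\Sigma_j$ where $\max(\xi_{j+1},\xi_{j+2})>\frac12$. We have $t_{j+1}\xi_{j+1}=t_j\xi_j+t_{j+2}\xi_{j+2}$ and $|t_{j+2}-t_j|<t_{j+1}$. Hence, on $\Sigma_j$, the inequality $\xi_{j+2}>\frac12$ implies $\xi_{j+1}>-\frac12$. It follows that $\Sigma_j\setminus P$ is the disjoint union of $\Sigma_j^+$ and $-\Sigma_j^+$.

An orbit in $\mathcal C_j$ stays there for finitely many steps in either time direction. On exit, $|\xi_{j+1}|<\frac12$ and $\xi_{j+3}=-\xi_j>\frac12$, so the exit point lies in $\Sigma_{j+1}^+$. A point of $\Sigma_j^+$ with $\xi_{j+1}<\frac12$ already lies in $\Sigma_{j+1}^+\cap\mathcal C_{j+1}$. Thus, on $\Sigma_j^+$,
$$E_j(z)=S^n(z)=z-2nV_j\in\Sigma_{j+1}^+$$
for some $n\ge0$, and $n$ cannot vanish twice in succession. In terms of the chain, $n=(-1)^{j-1}(u_{j+2}-u_{j-1})$. The same holds on $-\Sigma_j^+$ with signs reversed.

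This gives the correspondence in both directions, and the positivity statement. Finally, a regular chain with one point in $P$ has all its points equal. ∎

**Coordinates.** Define $(w_j,h_j)$ by requiring $u_i=\lambda_iw_j-(-1)^it_ih_j$ for $i=j,j+1$. A chain solves (2) with bounded error, so
$$u_i=\lambda_iw_j-(-1)^it_ih_j+O(1)\qquad(|i-j|\le10). \tag{3}$$
In particular, $w_j$ and $h_j$ change by $O(1)$ at each step, and a positive chain has $h_j\ge-O(1)$. Also $1+|z_j|$ is comparable to $1+|h_j|$, since the only relations among the $v_j$ are multiples of $\lambda$. Thus $h$ measures distance from the table, while $w$ is invisible in the billiard plane.

**Duality.** Put $\hat\alpha_j=\alpha_{-j}$. The triple $\hat\alpha=(\alpha_0,\alpha_2,\alpha_1)$ also satisfies (1). The sequence
$$\hat u_j=(-1)^{j+1}u_{-j}$$
has errors $\hat e_j=(-1)^{j+1}e_{-j}$ with respect to $\hat\alpha$, and satisfies $\hat u_j+\hat u_{j+3}\in\mathbb Z$. If all $u_j$ lie in $\frac12\mathbb Z$, it is a chain for $\hat\alpha$. Taking $\hat\lambda_j=t_{-j}$ and $\hat t_j=\lambda_{-j}$, we get
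$$(\hat w_j,\hat h_j)=(h_{-j},w_{-j})+O(1). \tag{4}$$

## 3. The first integral

**Lemma 2.** *If a real sequence has all $|e_j|\le\frac12$, then $|u_{j+6}-u_j|<2$ whenever $3\nmid j$.*

*Proof.* Expanding and using (1) gives
$$u_{j-3}-u_{j+3}=e_{j-2}-\alpha_{j+1}e_{j-1}+(1+\alpha_{j+1}\alpha_{j+2})e_j+\alpha_{j+2}e_{j+1}+e_{j+2}.$$
If $3\nmid j$, then $\alpha_{j+1}$ and $\alpha_{j+2}$ have opposite signs. If their absolute values are $a$ and $b$, the right side has absolute value at most $2-\frac12(1-a)(1-b)$. ∎

The *class* of a chain is $\kappa=(u_0,u_1,u_2)\bmod\mathbb Z^3$. Fix $\kappa$ and put $L_j=\kappa_j+\mathbb Z$. For $x\in L_j$, let $f_j(x)$ be the unique element of $L_{j+1}-L_{j-1}$ with
$$\alpha_jx-f_j(x)\in[-\tfrac12,\tfrac12).$$
Extend $f_j$ to $\mathbb R$ by linear interpolation. The standard chains of class $\kappa$ are exactly the solutions, with $u_j\in L_j$, of
$$u_{j+1}-u_{j-1}=f_j(u_j). \tag{5}$$
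Such a chain is determined by any two consecutive terms.

The slopes of $f_1,f_2$ lie in $\{0,1\}$, and those of $f_0$ lie in $\{-1,0\}$. Hence the difference $d$ of two solutions satisfies
$$d_{j+1}=d_{j-1}+r_jd_j,\qquad r_j\in\begin{cases}[0,1],&3\nmid j,\\ [-1,0],&3\mid j.\end{cases} \tag{6}$$

**Lemma 3.** *Let $u$ be standard and put $d_j=u_{j+6}-u_j$. Then $|d_j|\le2$, and $|d_j|=2$ implies $|d_{j-1}|=1$. Moreover, $f_j$ is affine between $u_j$ and $u_{j+6}$.*

*Proof.* There is nothing to prove if $|d_j|\le1$. By Lemma 2 we may therefore take $j=0$, and by symmetry of the argument $d_0\ge2$. Since $|d_{\pm1}|,|d_{\pm2}|\le1$, the relations
$$d_2=d_0+r_1d_1,\qquad d_0=d_{-2}+r_{-1}d_{-1}$$
force $d_0=2$, $d_1=-1$ and $d_{-1}=1$. Then $f_0(u_6)-f_0(u_0)=d_1-d_{-1}=-2$, so $f_0$ has slope $-1$ on the whole interval. ∎

Choose primitives $F_j$ of $f_j$ with $F_{j+3}=F_j$.

**Proposition 4.** *For a standard chain, the quantity*
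$$I(u)=\sum_{i=j}^{j+5}(-1)^i\big(u_iu_{i+1}-F_i(u_i)\big)+\frac{(-1)^j}{2}(u_{j+5}+u_{j-1})(u_{j+6}-u_j)$$
*is independent of $j$. It is a half-integer unless $u$ is 6-periodic. If $G_j(x)=\int_0^x(\alpha_js-f_j(s))\,ds$, then for every $k$,*
$$\sum_{i=3k}^{3k+5}(-1)^iG_i(u_i)=I(u)+O(1). \tag{7}$$

*Proof.* Call the expression $I_j$. Expanding and using (5),
$$(-1)^j(I_{j+1}-I_j)=\frac{u_{j+6}-u_j}{2}\big(f_j(u_j)+f_j(u_{j+6})\big)-\int_{u_j}^{u_{j+6}}f_j.$$
This vanishes by Lemma 3.

Put $\beta(u)=u_0u_1-u_1u_2+u_2u_3-u_3u_4+u_4u_5-u_5u_0$. Taking $j=0$ gives
$$I=\beta(u)+\int_{u_0}^{u_3}f_0-\int_{u_1}^{u_4}f_1+\int_{u_2}^{u_5}f_2-\tfrac12(u_5-u_{-1})(u_6-u_0). \tag{8}$$
For any real triple $m$, this expression is unchanged when $u$ and $f_j$ are replaced by
$$y=u-m,\qquad g_j(x)=f_j(x+m_j)-m_{j+1}+m_{j-1}. \tag{9}$$
Indeed, $\beta(u)-\beta(y)=\sum_{i=0}^5(-1)^iy_i(m_{i+1}-m_{i-1})$, and the integrals change by the opposite amount.

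Take $m=(u_0,u_1,u_2)$. Then $y$ is integral and $g_j(\mathbb Z)\subset\mathbb Z$. For integers $a,b$ we have $2\int_a^bg_j\equiv g_j(a)+g_j(b)\pmod2$. Since $g_i(y_i)=y_{i+1}-y_{i-1}$, we get, with $d$ as in Lemma 3,
$$2I\equiv d_{-1}+d_0+d_{-1}d_0\pmod2.$$
If this is even, both $d_{-1}$ and $d_0$ are even. By Lemmas 2 and 3 they both vanish, so $u$ is 6-periodic.

Finally, the quadratic form $\beta(x)-\frac12\sum_{i=0}^5(-1)^i\alpha_ix_i^2$ has zero gradient at every solution of (2). By (3), its value at $(u_0,\dots,u_5)$ is $O(1)$. So (8) gives (7) for $k=0$, and shifting the chain gives the general case. ∎

We record three symmetries. Shifting a chain by three changes the sign of $I$. Adding a multiple of $\lambda$ preserves $I$, by (9). Finally, call a class *regular* if all its chains are regular; almost every class is. In a regular class $I(-u)=I(u)$, because the functions for $-\kappa$ are $-f_j(-x)$.

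## 4. Walls and doors

Put $\mu=\min_j\min(|\alpha_j|,1-|\alpha_j|)$. For a real triple $m$, set
$$c_j=c_j(m)=m_{j-1}+\alpha_jm_j-m_{j+1}=\varphi_j\Big(\sum_{i=0}^2m_iv_i\Big).$$
Note that $\sum_{j=0}^2t_jc_j=0$.

Let $u$ be any real sequence with all $|e_j|\le\frac12$. Write
$$y_j=u_j-m_j,\qquad D_j=y_j+y_{j+3}.$$
Call $m$ a *wall* for $u$ if all $|c_j|<\mu/2$ and all $D_j$ are integers. Its *position* is $w(m)=m_0/\lambda_0$. Since $m=w(m)\lambda+O(1)$, (3) gives
$$\begin{aligned}y_j&=\lambda_j(w_j-w(m))-(-1)^jt_jh_j+O(1),\\ D_j&=2\lambda_j(w_j-w(m))+O(1).\end{aligned} \tag{10}$$

Say that $u$ is *left* at time $k$ if $D_{3k},D_{3k+1}\le0$, and *right* at time $k$ if both are $\ge0$. A *door* is an index $j$ with $D_j=0$ and $D_{j+1}\ne D_{j-1}$. We have
$$\begin{aligned}y_{j+1}-y_{j-1}&=\alpha_jy_j+c_j-e_j,\\ D_{j+1}-D_{j-1}&=\alpha_jD_j+2c_j-e_j-e_{j+3}.\end{aligned} \tag{11}$$
Consequently, at a door,
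$$w_j=w(m)+O(1),\qquad |e_j|\ge\tfrac12-2|c_j|. \tag{12}$$

**Lemma 5.** *Suppose $u$ is left at time $0$ but not at time $1$. Then there is a door at $1$ or $2$, or else*
$$D_0=D_1=D_2=D_3=0,\qquad D_4=1.$$
*The same holds for "right", with $D_4=-1$. In every case there is a door at $1$, $2$ or $3$.*

*Proof.* The error term in the second line of (11) has absolute value less than $1+\mu$. If $D_j\ne0$, integrality therefore places $D_{j+1}-D_{j-1}$ between $0$ and $\operatorname{sgn}(\alpha_j)D_j$. So $D$ satisfies (6) at every index that is not a door.

Suppose $1$ and $2$ are not doors. Then $D_2=D_0+r_1D_1\le0$ and $D_3=D_1+r_2D_2\le0$, so $D_4>0$. By Lemma 2, $D_4-D_1=u_7-u_1\le1$. Hence $D_4=1$, $D_1=0$, $D_2=D_0$ and $D_3=r_2D_2$.

If $D_3\ne0$, then $D_4=(1+r_2r_3)D_2\le0$, which is false. Thus $D_3=0$. Now (11) gives $D_4-D_2<2$, so $D_2=0$. For "right", negate $u$ and $m$. ∎

From now on $P$ is totally irrational. In particular, each $\alpha_j$ is irrational.

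**Proposition 6.** *A standard chain for which $h_j$ is bounded on a half-line of indices is periodic.*

*Proof.* Suppose $w_j$ is unbounded on that half-line. By Kronecker's theorem, each of the two rays along $\lambda$ is dense modulo $\mathbb Z^3$. So there are walls $m\equiv(u_0,u_1,u_2)\pmod{\mathbb Z^3}$ with $c(m)$ arbitrarily small and $w(m)$ arbitrarily large of either sign.

Choose the sign so that the chain passes from one side of the wall to the other within the half-line. By Lemma 5 it has a door $j$ there. By (10) and (12), the integer $y_j$ is bounded independently of $m$. By (11) and (12),
$$\|\alpha_jy_j-\tfrac12\|\le3|c_j|.$$
This is impossible for small $c$, because $\alpha_j$ is irrational.

Thus $w_j$ is bounded too, and $u$ takes finitely many values on the half-line. The recurrence (5) is invertible and 3-periodic in $j$, so $u$ is periodic. ∎

With Lemma 1, this proves **Theorem B(1)**.

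## 5. The vertex chain

For the class $(0,0,\frac12)$, the values of the $f_j$ on $L_j$ are
$$f_0(x)=\lfloor\alpha_0x\rfloor+\tfrac12,\qquad f_1(x)=\lfloor\alpha_1x\rfloor+\tfrac12,\qquad f_2(x)=\lfloor\alpha_2x+\tfrac12\rfloor. \tag{13}$$
Let $u^*$ be the standard chain of this class with $u_1^*=0$ and $u_2^*=-\frac12$. Direct calculation gives
$$(u_{-1}^*,u_0^*,\dots,u_7^*)=(-\tfrac12,\,-1,\,0,\,-\tfrac12,\,0,\,0,\,\tfrac12,\,0,\,1).$$
Its point $z_4^*=v_2/2$ is a vertex of $P$. Formula (8) gives $I(u^*)=\frac12$.

Call a wall *$R$-clear* if $\|n\alpha_j\|>6|c_j|$ for $j=1,2$ and all integers $1\le n\le2R$.

**Lemma 7.** *Let $m$ be an $R$-clear wall for a chain $u$. Suppose that $y_0,y_1\in\mathbb Z$, that $y_2\in\mathbb Z+\frac12$, and that $|y_1|,|y_2|\le R$. Suppose also that either $c_0,c_1>0$, or $c=0$ and $u$ is standard.*

*(a) If $u$ is right at time $0$, it is right at time $1$.*

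*(b) If $u$ is standard, $|I(u)|=\frac12$, and $u$ is left at time $0$ but not at time $1$, then $y_i=u_i^*$ for $0\le i\le5$.*

*Proof.* We first show that
$$y_1=y_4=0\quad\Longrightarrow\quad y_i=u_i^*\ \ (0\le i\le5). \tag{14}$$
By (11),
$$|y_3|\le\alpha_2|y_2|+|c_2|+\tfrac12<|y_2|+\tfrac12,$$
so $|y_3|\le|y_2|-\frac12$. If $y_3\ne0$, then similarly
$$|y_2|\le|\alpha_0||y_3|+|c_0|+\tfrac12<|y_3|+\tfrac12,$$
a contradiction. Thus $y_3=0$. By the hypothesis on $c$, whenever $y_j=0$ the half-integer $y_{j+1}-y_{j-1}=c_j-e_j$ equals $\frac12$. Applying this for $j=1,3,4$ proves (14). Note that the conclusion of (14) gives $D_0=-1$.

Next suppose that $j\in\{1,2\}$ is a door. By (12), $\|2e_j\|\le4|c_j|$, so (11) gives $\|2y_j\alpha_j\|\le6|c_j|$. Clearness forces $y_j=0$. Hence $j=1$, and (14) applies.

(a) A door at $1$ or $2$ would give $D_0=-1$. The other alternative in Lemma 5 would give $2c_0-e_3-e_6=-1$. Both contradict the hypotheses.

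(b) By Lemma 5, it remains to exclude $D_0=D_1=D_2=D_3=0$. Assume these equalities. With $g_j$ as in (9), put $\psi_j(x)=g_j(x)+g_j(-x)$. At an interpolation node, $\psi_j(x)$ is an integer of the form $2c_j-e-e'$ with $e,e'\in[-\frac12,\frac12)$. Therefore
$$\psi_0,\psi_1\ge0,\qquad\psi_0(0)=\psi_1(0)=1.$$
If $\psi_2(x)\ne0$ at a node, the estimate used for doors gives $\|2x\alpha_2\|\le6|c_2|$. So $\psi_2$ vanishes on $[-|y_2|,|y_2|]$.

We have $\beta(y)=0$ and $y_6=y_0$. Formula (8) thus becomes
$$I(u)=\int_0^{y_3}\psi_0+\int_0^{y_1}\psi_1. \tag{15}$$
By (14), $y_1\ne0$. Also
$$y_2=-y_3+g_1(y_1),\qquad y_3=y_1+g_2(y_2).$$
Since $|c_j|<\mu/2$, the half-integer $g_1(y_1)$ has the sign of $y_1$, and $g_2(y_2)$ is zero or has the sign of $y_2$. If $y_1y_3\le0$, the first equation gives $y_2$ the sign of $y_1$, and the second then gives $y_1y_3>0$, a contradiction.

So $y_1$ and $y_3$ are nonzero integers of the same sign. The two integrals in (15) then have the same sign, and each has absolute value at least $\frac12$. This contradicts $|I(u)|=\frac12$. ∎

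The wall $m=0$ is $R$-clear for every $R$. The chain $u^*$ is right at time $1$ but not at time $0$. By Lemma 7(a), applied to its shifts, it is right at all times $k\ge1$. Hence it is not periodic. By (10) and Proposition 6,
$$w_j^*\ge-O(1)\ \text{ for }j\ge0,\qquad h_j^*\text{ is unbounded in both directions.} \tag{16}$$

The chain $u^*$ is not regular. However, $|e_j^*|=\frac12$ occurs only for $j\equiv0,1\pmod3$, and then $e_j^*=-\frac12$. This gives the following observation.

> $(\ast)$ Given $N$, if $c_0(m)$ and $c_1(m)$ are positive and small enough, then the errors $e_j^*+c_j(m)$ of $u^*+m$ lie in $(-\frac12,\frac12)$ for $|j|\le N$.

For almost every such real $m$, the class of $u^*+m$ is regular, so this finite piece extends to a regular chain. Its points on that piece are $z_j^*+\sum m_iv_i$, and $\sum m_iv_i$ is arbitrarily small. By (16) and Lemma 1, this proves **Theorem B(2)**. Since $u_3^*-u_0^*=1$, it also shows that $u^*$ is positive.

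Call a totally irrational hexagon *recurrent* if for every $\rho>0$ there are $k\ge1$ and $m\in\mathbb Z^3$ such that
$$u^*_{3k+i}=u_i^*+m_i\quad(0\le i\le5),\qquad 0<c_0(m),c_1(m)<\rho. \tag{17}$$

**Proposition 8.** *A recurrent hexagon has uncountably many erratic orbits.*

*Proof.* Let $\tau$ be the shift by three on $(\mathbb R^2)^{\mathbb Z}$, with the product topology. Let $Y$ be the closure of the $\tau$-orbit of $z^*=(z_j^*)$. It is completely metrizable, and every element of $Y$ is the sequence of points of a chain.

Choose solutions $(k_n,m^{(n)})$ of (17) with $\rho\to0$. Then $k_n\to\infty$, since $k$ determines $m$. The vectors $\theta_n=\sum m_i^{(n)}v_i$ are nonzero and tend to $0$. By $(\ast)$ and uniqueness in (5), for each fixed $j$ and all large $n$,
$$(\tau^{k_n}z^*)_j=z_j^*+\theta_n\in\Sigma_j.$$
Thus $\tau^{k+k_n}z^*\to\tau^kz^*$ for every $k$. It follows that $Y$ has no isolated points, that every forward tail of the orbit of $z^*$ is dense in $Y$, and that each open set $\{\zeta\in Y:\zeta_j\in\Sigma_j\}$ is dense.

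Since the forward tails are dense, for each nonempty open $U\subset Y$ and each $N$ the open sets $\bigcup_{k>N}\tau^kU$ and $\bigcup_{k>N}\tau^{-k}U$ are dense. Let $U$ range over a countable base. By Baire's theorem, uncountably many $\zeta\in Y$ come from regular chains and have all forward and backward $\tau$-tails dense in $Y$.

By (16), each such $\zeta$ is unbounded in both directions. It also accumulates at $z_4^*=v_2/2$ in both directions. By Lemma 1 it gives an erratic orbit, and each orbit accounts for only countably many $\zeta$. ∎

## 6. Forcing the vertex chain to return

Fix $0<\varepsilon\le1$. Call a reduced fraction $p/q$ *balanced* if
$$\Big|\sum_{n=1}^N\Big(\Big\{\frac{np}q\Big\}-\frac12+\frac1{2q}\Big)\Big|\le q^\varepsilon\quad\text{for all }N\ge1.$$
The sum is $q$-periodic in $N$. Let $A_\varepsilon$ be the set of $\alpha\in(-1,0)$ such that
$$0<\alpha-p/q<q^{-3-6\varepsilon} \tag{18}$$
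for infinitely many balanced fractions. Its elements are irrational. For $\varepsilon=1$ every fraction is balanced, so for example $-1+\sum_{n\ge1}10^{-n!}\in A_1$.

We use the following classical estimates [KN, Chapter 2, §§3 and 5]. For almost every $\alpha$ and every $\delta>0$,
$$\|n\alpha\|\gg n^{-1-\delta},\qquad\sup_x\Big|\sum_{n=1}^N\big(\{x+n\alpha\}-\tfrac12\big)\Big|\ll N^\delta, \tag{19}$$
with constants depending on $\alpha$ and $\delta$.

**Proposition 9.** *If $\alpha_0\in A_\varepsilon$, then the hexagon $(\alpha_0,\alpha_1)$ is recurrent for almost every $\alpha_1\in(0,-\alpha_0)$.*

*Proof.* For a balanced fraction satisfying (18), with $q$ large, put
$$\eta=\alpha_0-\frac pq,\qquad\rho=q^{-1-2\varepsilon},\qquad K=\lceil q^{1+3\varepsilon}\rceil,\qquad R=q^{1+3\varepsilon/2},\qquad B=q^{2+4\varepsilon}.$$
The first integral will confine $(w_j^*,h_j^*)$ to a thin neighborhood of the coordinate axes. A dual wall will block the vertical arm. The chain must then follow the horizontal arm through a wall to which Lemma 7(b) applies.

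*Step 1: choice of $\alpha_1$.* Since $\alpha_0$ is irrational, each rational relation among the $\lambda_j$ holds for at most one $\alpha_1$. Also $\alpha_1\mapsto\alpha_2$ is a diffeomorphism of $[0,-\alpha_0]$. So for almost every $\alpha_1$, the hexagon is totally irrational and both $\alpha_1,\alpha_2$ satisfy (19).

Call $\omega\in\mathbb R/\mathbb Z$ *good* if $\{k\omega:K<k\le2K\}$ meets every open arc of length $\rho$. By Dirichlet's theorem there is a reduced fraction $a/b$ with $b\le K$ and $|\omega-a/b|<1/(bK)$. Any $b$ consecutive multiples of $\omega$ then leave gaps shorter than $3/b$. Hence $\omega$ is good unless $b<3/\rho$, and the bad set has measure at most $6/(\rho K)\le6q^{-\varepsilon}$.

Put $\omega_j=(p+q)/(1-\alpha_j)$ for $j=1,2$. Multiplication by the nonzero integer $p+q$ preserves measure on $\mathbb R/\mathbb Z$. So the set of $\alpha_1$ for which $\omega_1$ or $\omega_2$ is bad has measure $O(q^{-\varepsilon})$. By Fatou's lemma, for almost every $\alpha_1$ both are good for infinitely many of our fractions. Fix such an $\alpha_1$ and such a fraction, with $q$ large. Constants below do not depend on $q$.

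*Step 2: two walls.* Choose $K<k\le2K$ and $m_1\in\mathbb Z$ with $0<k\omega_1-m_1<\rho$. Put $m=(kq,\ m_1,\ m_1-kp)$. Then
$$c_0=kq\eta\in(0,\rho),\qquad c_1=(1-\alpha_1)(k\omega_1-m_1)\in(0,\rho),\qquad c_2=O(\rho).$$
By (19), $m$ is an $R$-clear wall for $u^*$. Its position is comparable to $q^{2+3\varepsilon}$.

Repeat the construction for $\hat\alpha=(\alpha_0,\alpha_2,\alpha_1)$, using $\omega_2$ and choosing $\hat m_1$ to be a half-integer. This gives an $R$-clear wall $\hat m$ for $\hat u^*$, with $\hat c_0,\hat c_1>0$ and position comparable to $q^{2+3\varepsilon}$. Modulo $\mathbb Z^3$,
$$\hat u^*-\hat m\equiv(0,\tfrac12,0)-(0,\tfrac12,\tfrac12)\equiv(0,0,\tfrac12),$$
as Lemma 7 requires.

*Step 3: confinement.* We omit stars on $w$ and $h$. We claim that
$$|w_j|,|h_j|\le2B\quad\Longrightarrow\quad\min(|w_j|,|h_j|)=O(q^{1+\varepsilon}). \tag{20}$$
Consider nodes $x$ with $|x|=O(B)$. By (13) and (19), $G_1(x)$ and $G_2(x)$ are $O(q^\varepsilon)$.

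The function $\{n\alpha_0\}-\frac12$ is odd on the nonzero integers. For $0<n=O(B)$ we have $0<n\eta=o(1/q)$, so $\{n\alpha_0\}=\{np/q\}+n\eta$. Since $p/q$ is balanced,
$$G_0(x)=\sum_{n=1}^{|x|}\big(\{n\alpha_0\}-\tfrac12\big)+O(1)=-\frac{|x|}{2q}+\frac{\eta x^2}{2}+O(q^\varepsilon).$$

Let $i$ be a multiple of $3$ nearest to $j$. Since $I(u^*)=\frac12$, (7) gives
$$\big(|u_i^*|-|u_{i+3}^*|\big)\Big(-\frac1{2q}+\frac\eta2\big(|u_i^*|+|u_{i+3}^*|\big)\Big)=O(q^\varepsilon).$$
The second factor is $-(1+o(1))/(2q)$. By (3), the first has absolute value $2\min(\lambda_0|w_j|,t_0|h_j|)+O(1)$. This proves (20).

*Step 4: the return.* By (16), there is a first positive multiple $J$ of $3$ with $\max(|w_J|,|h_J|)>B$. Then (20) applies for $-10\le j\le J+10$. By (16) and positivity, $w_J,h_J\ge-O(1)$. So $h_J>B$ or $w_J>B$.

Suppose $h_J>B$. By (4), $\hat u^*$ is right of $\hat m$ at time $-J/3$, but not at time $0$. So it stops being right between two consecutive intermediate times, and Lemma 5 gives a door $j$ there. By (4) and (12), $h_{-j}$ is comparable to $q^{2+3\varepsilon}$. Then (20) gives $w_{-j}=O(q^{1+\varepsilon})$. By (10), the neighboring terms of $\hat u^*-\hat m$ have absolute value at most $R$. This contradicts Lemma 7(a).

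Therefore $w_J>B$. Now $u^*$ is left of $m$ at time $0$, but not at time $J/3$. So it stops being left between some times $\ell$ and $\ell+1$. At the resulting door $j$, the coordinate $w_j=w(m)+O(1)$ is comparable to $q^{2+3\varepsilon}$. By (20), $h_j=O(q^{1+\varepsilon})$, so the neighboring terms of $u^*-m$ have absolute value at most $R$.

The shift of $u^*$ by $3\ell$ has $|I|=\frac12$. Lemma 7(b) gives $u^*_{3\ell+i}=u_i^*+m_i$ for $0\le i\le5$, and $\ell\ge1$ because $m\ne0$. This is (17), and $\rho\to0$ as $q\to\infty$. ∎

**Lemma 10.** *The set $A_\varepsilon$ has Hausdorff dimension at least $2/(3+6\varepsilon)$ in every subinterval of $(-1,0)$.*

*Proof.* Let $x$ satisfy (19), and let $p/q$ be a continued fraction convergent of $x$. For $1\le n<q$ we have $|\{nx\}-\{np/q\}|<1/q$. Hence $p/q$ is balanced when $q$ is large. So almost every $x$ lies within $q^{-2}$ of infinitely many balanced fractions.

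We use the mass transference principle [BV, Theorem 2]. Let $0<s<1$ and $r_i\to0$. If almost every real number lies in infinitely many of the balls $B(x_i,r_i^s)$, then $\limsup B(x_i,r_i)$ has infinite $s$-dimensional Hausdorff measure in every interval.

Put $\nu=3+6\varepsilon$. Apply the principle with centers $p/q+\frac12q^{-\nu}$ and radii $\frac14q^{-\nu}$, over the balanced fractions with $|p|\le q^2$. Its hypothesis holds for every $s<2/\nu$, and points of these balls satisfy (18). ∎

**Proof of Theorem A.** By Proposition 8 it suffices to prove both assertions for the set of recurrent hexagons.

Marstrand's slicing theorem [F, Chapter 7] says that a planar set has dimension at least $1+\dim_HA$ if its vertical fibers over all points of a set $A$ have length bounded below by a positive constant. By Proposition 9 and Lemma 10, the recurrent hexagons therefore have dimension at least $1+2/(3+6\varepsilon)$ in every coordinate rectangle. Letting $\varepsilon\to0$ gives $5/3$. In particular, they are dense.

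Each term $u_j^*$ is a locally constant function of the parameters near a totally irrational hexagon. Indeed, every argument of a floor in (13) is either irrational or identically zero. So, for fixed $\rho$, solvability of (17) is an open condition within the $G_\delta$ set of totally irrational hexagons. Intersecting over $\rho=1/n$ shows that the recurrent hexagons form a dense $G_\delta$. ∎

## 7. Almost every orbit is periodic

Let $\Phi=E_6\circ\cdots\circ E_1$. This is an area-preserving bijection of $\Sigma_1$, up to null sets, and it sends $z_1$ to $z_7$.

**Lemma 11.** *For every measurable $Z\subset\Sigma_1$, almost every point of $Z$ returns to $Z$ infinitely often under $\Phi$.*

*Proof.* It suffices to show that a bounded measurable set $W$ with pairwise disjoint iterates is null. By central symmetry, we may assume that its chains are positive. Bounded sets have finite area, so the Borel–Cantelli lemma gives $|\Phi^{-n}z|\to\infty$ for almost every $z\in W$.

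Let $\rho>0$ be small. By simultaneous approximation, there is $\hat m\in\mathbb Z^3$ with all $|\hat c_j|<\rho$ and with arbitrarily large position $H$. It is a wall for the dual of every chain. If $H$ is large, then for almost every $z\in W$ the dual sequence is initially left and later is not. By Lemma 5, (4) and (12), the chain has an index $j$ with
$$\tfrac12-2\rho\le|\varphi_j(z_j)|\le\tfrac12,\qquad h_j=H+O(1).$$

Here $h_j$ is a linear function of $z_j$ that depends only on $j\bmod6$ and is linearly independent of $\varphi_j$. These conditions thus define six sets of area $O(\rho)$. Transport them to $\Sigma_1$ by the maps $E_i$. We obtain a set $X$ of area $O(\rho)$ that meets the $\Phi$-orbit of almost every point of $W$. Hence
$$|W|\le\sum_{n\in\mathbb Z}|\Phi^nW\cap X|\le|X|=O(\rho).$$
Let $\rho\to0$. ∎

Fix a regular class $\kappa$. The *curve* of a chain is the polygonal path through the successive points $p_n=(u_{6n+1},u_{6n+2})$ of $L_1\times L_2$.

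**Lemma 12.** *The curves of the nonperiodic chains of class $\kappa$ form a locally finite family of disjoint, simple, unbounded curves.*

*Proof.* The rule $p_n\mapsto p_{n+1}$ is a permutation of $L_1\times L_2$. By Lemma 2, its steps lie in $\{-1,0,1\}^2$. So we need only exclude two edges that form the two diagonals of a unit square.

In that situation, after shifting and possibly exchanging the two chains, their difference $d$ satisfies
$$(d_1,d_2)\in\{(0,1),(1,0)\},\qquad(d_7,d_8)=-(d_1,d_2).$$
We apply (6).

If $(d_1,d_2)=(0,1)$, then $d_3=r_2\ge0$ and $d_4=1+r_2r_3\ge0$. Hence $d_5,d_6\ge0$. Since $d_7=0$, we get $d_8=d_6\ge0$, a contradiction.

If $(d_1,d_2)=(1,0)$, working forward gives $d_4=r_3$ and $d_5=1+r_3r_4\ge0$. Working backward gives $d_6=r_7$ and $d_5=-1-r_6r_7\le0$. So $d_5=0$, $d_4=-1$ and $d_6=1$. This contradicts $d_6=d_4+r_5d_5$. ∎

**Proof of Theorem B(3).** Use the coordinates $(w,h)$ given by $(x_1,x_2)=(\lambda_1w+t_1h,\ \lambda_2w-t_2h)$. For a regular class $\kappa$, let $\Gamma_\kappa$ be the union of the curves of its positive nonperiodic chains. There is a constant $C$ such that every $\Gamma_\kappa$ lies in $\{h>-C\}$.

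The flow $\kappa\mapsto\kappa+s\lambda$ on $\mathbb R^3/\mathbb Z^3$ is ergodic, and it translates $\Gamma_\kappa$ in the $w$ direction. The map $(u_0,u_1,u_2)\mapsto z_1$ is a linear surjection with kernel $\mathbb R\lambda$. So, by Fubini's theorem, a measurable flow-invariant property of chains holds for almost every $z_1\in\Sigma_1$ exactly when it holds for all chains of almost every class. It therefore suffices to show that $\Gamma_\kappa$ is almost surely empty. Otherwise, by ergodicity, it is almost surely nonempty. Assume this.

An *access path* is a simple polygonal arc from the line $h=-C$ to a point of $\Gamma_\kappa$, whose interior lies in $\{h>-C\}\setminus\Gamma_\kappa$. Call a curve *exposed* if an access path ends on it. Equivalently, the curve meets the closure of the component of $\mathbb R^2\setminus\Gamma_\kappa$ that contains $\{h\le-C\}$. At least one curve is exposed. These notions are measurable in $\kappa$, since it suffices to follow polygonal paths with rational vertices until they first meet $\Gamma_\kappa$.

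*Almost surely there is exactly one exposed curve.* Call $p_n$ *$N$-exposed* if an access path of diameter less than $N$ ends on $[p_n,p_{n+1}]$. Such points have bounded $h$. So if the $N$-exposed points of a curve form a nonempty set with $w$ bounded below, the minimum of $w$ is attained, at finitely many of them.

Being such a minimizer is a flow-invariant property. It defines a subset of $\Sigma_1$ that each $\Phi$-orbit visits only finitely often, and this set is null by Lemma 11. The same holds for maximizers. Thus, almost surely, every exposed curve has access paths of bounded diameter arbitrarily far to the left and to the right.

Suppose $\gamma\ne\gamma'$ are both exposed, and let $\pi'$ be an access path to $\gamma'$. Take access paths to $\gamma$ far to the left and far to the right of $\pi'$. Together with an arc of $\gamma$ and a segment of $h=-C$, they form a Jordan curve. The path $\pi'$ enters its interior from that segment and never meets the Jordan curve again. Hence $\gamma'$ has a point inside. But $\gamma'$ is connected, unbounded and disjoint from the Jordan curve. This contradiction proves uniqueness.

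Let $\iota(\kappa)$ be the value of $I$ on the exposed curve. It is flow-invariant, hence almost surely constant. By Proposition 4 it is nonzero.

*On the other hand, $\iota(-\kappa)=-\iota(\kappa)$.* Use (5), with the interpolated functions $f_j$, to define a homeomorphism of the plane by
$$\sigma(x_1,x_2)=-(x_4,x_5).$$
It lies within bounded distance of the reflection $(w,h)\mapsto(-w,h)$. By Lemma 3, the sequence $(1-s)u_j+su_{j+6}$ solves (5) for $0\le s\le1$. So $\sigma$ maps the curve of $u$ onto the curve of the chain $(-u_{j+3})_j$, which is positive exactly when $u$ is.

Therefore $\sigma(\Gamma_\kappa)=\Gamma_{-\kappa}$, and $\sigma$ carries the exposed curve to the exposed curve. The symmetries recorded after Proposition 4 give $\iota(-\kappa)=-\iota(\kappa)$. This is impossible for an almost surely constant nonzero function.

Thus almost every point of $\Sigma_1\setminus P$ is periodic. Every $S$-orbit meets $\Sigma_1$, so almost every point of $\mathbb R^2\setminus P$ is periodic. Finally, near a periodic point some even power of $T$ is a translation with a fixed point, hence the identity. So the periodic set is open. ∎
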